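\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\i{{\rm i}}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\g{\mathfrak g}
\def\z{\mathfrak z}
\def\m{\mathfrak m}
\def\F{\mathcal F}
\def\E{\mathcal E}
\def\la{\langle}
\def\ra{\rangle}
\title{Cluster Asymptotics of the Zero Energy Wave Function in
${\rm SU}(N)$ Supersymmetric Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N$, we bound the normalizable zero energy state of the $d=9$
supersymmetric ${\rm SU}(N)$ matrix model by the product of
$({\rm length})^{-9+\varepsilon}$ over the edges of a minimal spanning tree of
the eigenvalues. Where the matrices split into $k$ distant blocks, we prove
that the state has a scaling limit of degree $-9(k-1)$, determined recursively
by the coefficients of the two--block tails.
\end{abstract}

\section{Introduction}

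The supersymmetric ${\rm SU}(N)$ matrix model in $d=9$ dimensions was recently
shown to have exactly one normalizable zero energy state for each $N$
\cite{oa}. This state lies at the bottom of the continuum and reaches far into
the valleys of commuting matrices. We are concerned with its form there.

For $N=2$, Fr\"ohlich, Graf, Hasler, Hoppe and Yau \cite{f} proved that there
is a unique invariant formal power series solution at infinity (see also
\cite{hs}). The tail of the actual ${\rm SU}(2)$ state has since been computed
numerically \cite{num}, and its coefficient has been found to be non--zero
\cite{boot,thr}. For $N>2$, a formal expansion leads to a free equation for the
eigenvalues \cite{k,hh}. That equation has many solutions, and different
candidates have been put forward \cite{bhs,hp,ly}. The one of Lin and Yin
\cite{ly} has degree $-9(N-1)$ and factorizes when eigenvalues approach each
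other. Recent work at general $N$ treats scattering \cite{qi}, and two distant
clusters in the mass--deformed model \cite{bmn}. To our knowledge, neither the
decay nor the factorization proposed by Lin and Yin has been proved for the
true state.

Here we prove a decay bound that holds on all of configuration space, including
all hierarchies of clusters within clusters. For $k$ clusters at distances of
order $R$ we show that $R^{9(k-1)}$ times the wave function converges. The
limit factorizes where two clusters meet, and this property determines it. The
only undetermined data are the coefficients of the two--cluster tails. We do
not compute these, and for $N>2$ we do not prove that they are non--zero.

In the interpretation of the model as a description of M--theory \cite{bfss},
the state is a graviton, and the result says that its leading $k$--graviton
component is generated by repeated splittings into two.

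As in \cite{f}, we work with the first order operators $Q$. The reduction to
the free equation goes back to \cite{f,hh,ly}, and a rigorous version using
corrected test functions is in \cite{oa}. We need a version with a rate,
uniform in the ratios of the distances. The decay is obtained by a blow--up
argument of the kind used in \cite{si}. The main new ingredient is Lemma 2,
whose simplest case says that the free supercharges form a canceling operator
in the sense of \cite{vs}.

Section \ref{sec:mod} defines the models and Section \ref{sec:res} states the
theorem. The proof occupies Section \ref{sec:pr} and two appendices. Subsection
\ref{sec:lem} and the appendices can be left for a second reading.

\section{The models}
\label{sec:mod}

Let $\g$ be the space of traceless hermitian $N\times N$ matrices, with scalar
product ${\rm tr}\,AB$, orthonormal basis $T_A$, and product
$A\times B=-\i[A,B]$. The configurations are $X=(X_1,\ldots,X_9)\in\g^9$. The
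fermions are hermitian operators $\Theta_\alpha(A)$, $\alpha=1,\ldots,16$,
linear in $A\in\g$, which act irreducibly on a space $\F$ and obey
\[
\{\Theta_\alpha(A),\Theta_\beta(B)\}=\delta_{\alpha\beta}\,{\rm tr}\,AB\;.
\]
The corresponding module for a subspace $\mathfrak a\subset\g$ is written
$\F_{\mathfrak a}$. Tensor products of these modules are graded. The group
$G={\rm SU}(N)$ acts by conjugation, and a function $\phi:\g^9\to\F$ is
{\it invariant} if
\begin{equation}
(X_s\times\nabla_s)\phi=M\phi\;,\qquad
M=\tfrac12T_A\,\Theta_\alpha(T_A\times T_B)\Theta_\alpha(T_B)\;,
\label{gauss}
\end{equation}
where $\nabla_s=T_A\,\partial/\partial X_{sA}$. With real symmetric
$16\times16$ Dirac matrices $\gamma^s$, the supercharges are
\[
Q_\beta=-\i\gamma^s_{\alpha\beta}\Theta_\alpha(\nabla_s)
+\tfrac12\gamma^{st}_{\beta\alpha}\Theta_\alpha(X_s\times X_t)\;.
\]
They satisfy
\begin{equation}
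\{Q_\alpha,Q_\beta\}=\delta_{\alpha\beta}H+\gamma^s_{\alpha\beta}X_{sA}\mathcal G_A\;,
\qquad H=-\Delta+V+H_F\;.
\label{alg}
\end{equation}
Here the $\mathcal G_A$ are proportional to the gauge generators,
$V=\sum_{s<t}|X_s\times X_t|^2$, and the matrix $H_F$ is linear in $X$. We put
$\|Q\phi\|^2=\frac18\sum_\beta\|Q_\beta\phi\|^2$, which equals
$\la\phi,H\phi\ra$ for all $\phi\in C_c^\infty$, and
$\la X\ra=(1+|X|^2)^{1/2}$.

We use two results of \cite{oa}: its main theorem, and the exterior estimate
stated in its Section 1.3.
\begin{itemize}
\item[(I)] The invariant ${\rm L}^2$ solutions of $Q_\beta\phi=0$ are the
multiples of one unit vector $\Omega_N$, which is ${\rm Spin}(9)$ invariant.
(We set $\Omega_1=1$.)
\item[(II)] There are $C$ and $R_0$ such that $\|\phi\|\le C\|\,|X|Q\phi\|$ for
all invariant $\phi\in C_c^\infty$ supported in $|X|>R_0$.
\end{itemize}
Together they give
\begin{equation}
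\|\phi-\la\Omega_N,\phi\ra\Omega_N\|\le C\|\la X\ra Q\phi\|
\label{poinc}
\end{equation}
for smooth invariant $\phi\in{\rm L}^2$. Indeed, (II) and radial cutoffs bound
$\|\phi\|$ by a multiple of $\|\la X\ra Q\phi\|$ plus the norm of $\phi$ on a
fixed ball. If (\ref{poinc}) failed, Rellich's theorem would therefore produce
a non--zero solution orthogonal to $\Omega_N$.

\section{Results}
\label{sec:res}

The potential $V$ vanishes on commuting tuples, which have joint eigenvalues
$x_1,\ldots,x_N\in\mathbb R^9$. Let $d_j(X)$ be the distance from $X$ to the
commuting tuples with at most $j$ distinct joint eigenvalues. Thus
$|X|=d_1\ge\ldots\ge d_N$. For commuting $X$ and $j<N$, $d_j(X)$ is comparable
to the length of the $j$-th longest edge of a minimal spanning tree of the
eigenvalues (Appendix 1). We measure the size of an invariant function near $X$
by
\[
[\phi](X)=\|\phi\|_{{\rm L}^2(G\cdot B(X,1))}\;,
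\]
where $B(X,q)$ is the ball of radius $q$ about $X$.

Let $\pi$ be a partition of $\{1,\ldots,N\}$ into $k$ blocks of sizes $N_a$.
Then $\g=\z\oplus\mathfrak l\oplus\m$, where the matrices in $\z$ are scalar on
each diagonal block, those in $\mathfrak l$ are block diagonal with traceless
blocks, and those in $\m$ vanish on the diagonal blocks. The space of centres
$E_\pi=\z^9$ has dimension
\[
n=9(k-1)\;.
\]
A point $x\in E_\pi$ has entries $x_i=x_a$ for $i$ in block $a$. Put
$\rho_{ab}=|x_a-x_b|$ and $\rho(x)=\min_{a\ne b}\rho_{ab}$. The subspaces
$x_a=x_b$ are called {\it walls}. The free supercharges on $E_\pi$ are
$D_\beta=-\i\gamma^s_{\alpha\beta}\Theta_\alpha(\nabla_{x_s})$, acting on
functions with values in $\F_\z$.

Off the walls we use the tubular coordinates
\[
X=x+Y+Z\;,\qquad Y\in\mathfrak l^9\;,\qquad
Z\in\mathcal N_x=\{Z\in\m^9: x_s\times Z_s=0\}\;.
\]
Call a pair $i<j$ {\it outer} if $i,j$ lie in different blocks. Let
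$\rho_{ij}=|x_i-x_j|$ and $\hat x_{ij}=(x_i-x_j)/\rho_{ij}$, and let
$\m_{ij}\subset\m$ be the real plane of matrices with entries only at $(i,j)$
and $(j,i)$. With products over outer pairs, set
\begin{gather*}
J(x)=\prod\rho_{ij}^2\;,\qquad
\psi_\pi(x,Y,Z)=J(x)^{1/2}\,\Omega_N(x+Y+Z)\;,\\
\Omega_\pi(Y)=\bigotimes_a\Omega_{N_a}(Y_a)\;,\qquad
\Gamma_x(Z)={\rm const}\bigotimes\rho_{ij}^4\,
\e^{-\rho_{ij}|Z_{ij}|^2/2}\,|F(\hat x_{ij})\ra\;.
\end{gather*}
Here $Z_{ij}$ is the component of $Z$ in $\m_{ij}^9$, and $\Gamma_x$ is the
normalized ground state of the transversal oscillators (Subsection
\ref{sec:lead}). Finally, for two blocks $\F_\z=44\oplus84\oplus128$, and we
define
\[
\tau(z)=|z|^{-11}z_sz_t|st\ra\;,\qquad z\in\mathbb R^9\;,
\]
where the symmetric traceless family $|st\ra$ spans the $44$.

\medskip\noindent
{\bf Theorem} {\it Let $N\ge2$.
\begin{itemize}
\item[(a)] For all $\varepsilon>0$ and $K$ there is a $C$ such that, for all $X$,
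\[
[\Omega_N](X)\le C\,(1+d_N(X))^{-K}\prod_{j=1}^{N-1}(1+d_j(X))^{-9+\varepsilon}\;.
\]
\item[(b)] There is a $\delta>0$ and, for each $\pi$ with $k\ge2$ blocks, a
solution $U_\pi$ of $D_\beta U_\pi=0$ off the walls, homogeneous of degree
$-9(k-1)$, with the following property. For each compact
$\mathcal K\subset E_\pi$ that avoids the walls,
\[
R^{9(k-1)}\psi_\pi(Ry,Y,Z)=U_\pi(y)\otimes\Omega_\pi(Y)\otimes\Gamma_{Ry}(Z)
+{\rm O}(R^{-\delta})
\]
in the ${\rm L}^2(\d y\,\d Y\,\d Z)$ norm over $y\in\mathcal K$,
$|Y|\le R^{1/5}$, $|Z|\le1$.
\item[(c)] For $k=2$, $U_\pi=c_{N_1N_2}\tau(y_1-y_2)$ with a constant
$c_{N_1N_2}$. For $k\ge3$, let $\sigma$ arise from $\pi$ by merging the blocks
$a,b$, and let $y'$ be the orthogonal projection of $y$ onto the wall
$E_\sigma$. Then
\begin{equation}
U_\pi(y)-U_\sigma(y')\otimes c_{N_aN_b}\tau(y_a-y_b)
\label{fact}
\end{equation}
extends smoothly across every point of $E_\sigma$ that lies on no other wall.
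Moreover,
\begin{equation}
|U_\pi(y)|\le C_\varepsilon\,(|y|/\rho(y))^\varepsilon\prod_{j<k}d_j(y)^{-9}
\qquad\hbox{for all }\varepsilon>0\;,
\label{Ub}
\end{equation}
and $U_\pi$ is the only solution with the singularities (\ref{fact}) and the
bound (\ref{Ub}).
\end{itemize}}

\noindent
In (\ref{fact}) the fermionic modules are identified compatibly with their
factorizations for $\pi$, for $\sigma$ and for the merged block. This fixes a
phase.

\medskip\noindent
{\bf Remarks} 1. In \cite{f} the factors $J^{1/2}$ and $\rho_{ij}^4$ are counted
as part of the power $r^{-\kappa}$. In that convention our exponent is
\[
\kappa=9(k-1)-3\sum_{a<b}N_aN_b\;.
\]
For $N=2$ this is the value $6$ found there. The case $k=N$ is the scaling
proposed in \cite{ly}. We make no claim about the closed formula for $U_\pi$
given in that paper.

\noindent
2. By (a) and the count in Appendix 1, the probability that $d_j\ge R_j$ for
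all $j<N$ is at most $C\prod_j(1+R_j)^{-9+\varepsilon}$. In particular, $k$
clusters at mutual distances at least $R$ occur with probability
${\rm O}(R^{-9(k-1)+\varepsilon})$, and $|X|$ has finite moments of all orders
less than $9$.

\noindent
3. By (c), $U_\pi\ne0$ if and only if the blocks can be merged, two at a time,
into a single one so that all constants $c$ met on the way are non--zero. Only
in that case is the degree $-9(k-1)$ attained; otherwise (b) gives a faster
decay. For $c_{11}\ne0$ see \cite{boot,thr}.

\section{Proof}
\label{sec:pr}

Constants implied by $\lesssim$, $\asymp$ and ${\rm O}(\cdot)$ may depend on $N$
and on fixed exponents, but not on the ratios of the $\rho_{ab}$. The number
$\varepsilon>0$ is arbitrarily small and may change from line to line. We fix a
smooth cutoff $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

We start by expanding the supercharges. Fix $\pi$ and $x\in E_\pi$ with
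$\rho=\rho(x)$ large, and consider the affine slice
\[
\Sigma_x=\{x+W+Z:\ W=w+Y,\ w\in E_\pi,\ Y\in\mathfrak l^9,\ Z\in\mathcal N_x\}
\]
with Lebesgue measure. Put $\psi_x(W,Z)=J(x)^{1/2}\Omega_N(x+W+Z)$. For
invariant $f\ge0$ and $q\le c_0\rho$, where $c_0$ is a small constant, Appendix
1 shows that
\begin{equation}
J(x)\int_{\Sigma_x\cap B(x,q)}f\asymp\int_{G\cdot B(x,q)}f\;.
\label{slice}
\end{equation}

Let $\Pi$ be the projection onto $\m$, let $\hat\rho$ act on $\m_{ij}$ as
$\rho_{ij}$, and let $e_sA=\hat\rho^{-1}(A\times x_s)$. Then $e$ maps $\m$
isometrically onto the normal space of $\Sigma_x$, so that
$\nabla=\nabla_W+\nabla_Z+e\omega$. On invariant functions the
$\m$--component of (\ref{gauss}) determines the normal derivative $\omega$:
\begin{gather*}
(1+\Xi)\omega=\omega^1+\omega^2+\omega^3\;,\qquad
\Xi A=\hat\rho^{-1}\Pi\bigl((W_s+Z_s)\times e_sA\bigr)\;,\\
\omega^1=-\hat\rho^{-1}(W_s\times\nabla_{Z_s})\;,\quad
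\omega^2=\hat\rho^{-1}\Pi(M-Z_s\times\nabla_{Z_s})\;,\quad
\omega^3=-\hat\rho^{-1}(Z_s\times\nabla_{W_s})\;.
\end{gather*}
Note that $\|\Xi\|\lesssim|W+Z|/\rho$. Hence, on $\Sigma_x\cap B(x,c_0\rho)$,
\begin{equation}
\widetilde Q_\beta\psi_x=0\;,\qquad
\widetilde Q_\beta=Q^0_\beta+Q^{\rm sl}_\beta+B^1_\beta+B^2_\beta+B^3_\beta\;.
\label{exp}
\end{equation}
The slow part $Q^{\rm sl}_\beta=D_\beta+Q^{\rm cl}_\beta$ consists of the free
supercharge in $w$ and the supercharges of the blocks in $Y$. With
$P_\beta(\omega)=-\i\gamma^s_{\alpha\beta}\Theta_\alpha(e_s\omega)$, the other
terms are
\begin{align*}
Q^0_\beta&=-\i\gamma^s_{\alpha\beta}\Theta_\alpha(\nabla_{Z_s})
+\gamma^{st}_{\beta\alpha}\Theta_\alpha(x_s\times Z_t)\;,\\
B^1_\beta&=\gamma^{st}_{\beta\alpha}\Theta_\alpha(W_s\times Z_t)+P_\beta(\omega^1)\;,\\
B^2_\beta&=\tfrac12\gamma^{st}_{\beta\alpha}\Theta_\alpha(Z_s\times Z_t)+P_\beta(\omega^2)\;,
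\qquad B^3_\beta=P_\beta(\omega-\omega^1-\omega^2)\;.
\end{align*}
The derivatives in $\widetilde Q_\beta$ have bounded coefficients, so its
commutator with a cutoff is bounded by a multiple of the gradient of that
cutoff.

We shall also need to sum local bounds over the internal variables. For
$9/2<p<9$ and $K\ge10N^2$ define the weight
\[
\Lambda(X)=(1+d_N(X))^K\prod_{j<N}(1+d_j(X))^p\;.
\]
For $|w_0|\le\rho^{1/2}$ define the cell
\[
\mathcal C(x,w_0)=\{x+w+Y+Z:\ |w-w_0|\le1,\ |Y+Z|\le N\rho^{1/2},\ Z\in\m^9\}\;.
\]
Appendix 1 shows that, if $[\phi]\le1/\Lambda$ on a cell $\mathcal C$, then
\begin{equation}
\|\phi\|_{{\rm L}^2(G\cdot(\mathcal C\cap\{|Y|\ge q\}))}
\lesssim(1+q)^{9/2-p}\prod_{j<k}d_j(x)^{-p}\;,\qquad(q\ge0)\;.
\label{cell}
\end{equation}
For $k=1$ the same holds with $\mathcal C=\g^9$.

\subsection{The equation at leading order}
\label{sec:lead}

The operator $Q^0_\beta$ is a sum over outer pairs of rescaled copies of the
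leading supercharge of \cite[Section 4.1]{f}. The computation behind
(\ref{alg}) gives
\[
2(Q^0_\beta)^2=H^0+\gamma^s_{\beta\beta}x_{sA}\mathcal G_A\;,\qquad
H^0=\sum H^0_{ij}
\]
(no sum over $\beta$), with the generators acting on $Z$ and $\F_\m$. Here
$H^0_{ij}=-\Delta_{Z_{ij}}+\rho_{ij}^2|Z_{ij}|^2+{\rm O}(\rho_{ij})$ commutes
with $Q^0_\beta$, and is unitarily equivalent to $\rho_{ij}$ times a fixed
oscillator. By \cite{f} this oscillator is non--negative, and its kernel is
spanned by a Gaussian times a vector $|F(\hat x_{ij})\ra\in\F_{\m_{ij}}$. That
vector is invariant under rotations of $\m_{ij}$ and under the stabilizer
${\rm Spin}(8)$ of $\hat x_{ij}$. We may thus choose it to depend
${\rm Spin}(9)$--equivariantly on $\hat x_{ij}$.

So $\Gamma_x$ spans the kernel of $H^0$, and the gap is $\gtrsim\rho$. Spanning
a one--dimensional representation, $\Gamma_x$ is invariant under each
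${\rm SU}(N_a)$. We call a vector {\it neutral} if it is invariant under the
torus generated by $\z$. On neutral vectors, $2(Q^0_\beta)^2=H^0$.

Since $Q^0_\beta$, $D_\beta$ and $Q^{\rm cl}_\beta$ anticommute,
\[
\E(\psi)^2:=\|(Q^0+Q^{\rm sl})\psi\|^2
=\la\psi,H^0\psi\ra+\|\nabla_w\psi\|^2+\|Q^{\rm cl}\psi\|^2\;.
\]
If $\psi$ is supported in $|W+Z|\le q$, with $1\le q\le c_0\rho$, then Appendix
2 gives
\begin{equation}
\|B^l_\beta\psi\|\lesssim\frac q\rho\,\E(\psi)+\frac q{\rho^{1/2}}\|\psi\|\;,
\qquad\hbox{hence}\qquad
\E(\psi)\lesssim\|\widetilde Q\psi\|+\frac q{\rho^{1/2}}\|\psi\|\;.
\label{en}
\end{equation}

\subsection{The equation for the centres}

Let $\eta(w)$ be smooth and radial, with integral $1$ and support in $|w|\le1$.
Put $r=(\sum_{a<b}\rho_{ab}^{-2})^{-1/4}\asymp\rho^{1/2}$ and
$\chi_x=\chi(|Z|)\prod_a\chi(|Y_a|/r)$. The wave function of the centres is
defined by a partial scalar product,
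\[
u_\pi(x)=\int\eta(w)\,\chi_x\,\la\Omega_\pi\otimes\Gamma_x,\psi_x\ra\,
\d w\,\d Y\,\d Z\in\F_\z\;.
\]

\noindent
{\bf Lemma 1} {\it If $|Y|^2\Omega_\pi\in{\rm L}^2$, then}
\[
|u_\pi(x)|+\rho^{3/2}|D_\beta u_\pi(x)|\lesssim
\|\Omega_N\|_{{\rm L}^2(G\cdot\mathcal C(x,0))}\;.
\]

\noindent
{\it Proof.} The bound on $u_\pi$ follows from (\ref{slice}). For the rest we
measure errors in units of the right hand side, fix $\beta$, and write
$\{f\}=\la\chi_xf,\psi_x\ra$.

Call $h(Z)$ an {\it oscillator vector} if its norm and its number of quanta are
${\rm O}(1)$. This class is preserved by $\rho_{ij}^{1/2}Z_{ij}$, by
$\rho_{ij}^{-1/2}\nabla_{Z_{ij}}$ and by the fermions of $\m$. The term
$Z\times\nabla_Z$ in $\omega^2$ involves three distinct blocks, for which the
triangle inequality gives
\begin{equation}
\rho_{ab}^{-1}\rho_{ac}^{-1/2}\rho_{cb}^{1/2}\le2/\rho\;.
\label{tri}
\end{equation}
For a function $g(W)$ and a neutral oscillator vector $h$ we therefore have, on
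the support of $\eta\chi_x$,
\begin{equation}
\begin{gathered}
B^{1*}_\beta(gh)=\rho^{-1/2}\sum_l(W_lg)h_l\;,\qquad
B^{2*}_\beta(gh)=\rho^{-1}\sum_l(\theta_lg)h'_l\;,\\
\|B^{3*}_\beta(gh)\|\lesssim\rho^{-3/2}\bigl(\|\la W\ra^2g\|+\|\nabla g\|\bigr)\;.
\end{gathered}
\label{sizes}
\end{equation}
The $W_l$ are the components of $W$, the $\theta_l$ are bounded matrices on
$\F_{\z\oplus\mathfrak l}$, and $h_l,h_l'$ are neutral oscillator vectors. For
the last bound, write
$\omega-\omega^1-\omega^2=(1+\Xi)^{-1}(\omega^3-\Xi\omega^1-\Xi\omega^2)$, and
note that derivatives of $\Xi$ are ${\rm O}(\rho^{-1})$.

Let $g_0=\eta\,v\otimes\Omega_\pi$ with a unit vector $v\in\F_\z$, so that
$Q^{\rm sl}_\beta g_0=D_\beta g_0$. The equations $H\Omega_{N_a}=0$ and $V\ge0$
imply $\la Y\ra\nabla\Omega_\pi\in{\rm L}^2$. Hence each of the functions
\[
g=\theta g_0\;,\qquad g=W_lg_0\;,\qquad
g=Q^{\rm sl}_\beta(W_lg_0)=\theta g_0+W_lD_\beta g_0\;,
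\]
with $\theta$ a bounded matrix, satisfies
$\|\la W\ra g\|+\|\nabla g\|+\|Q^{\rm sl}_\beta g\|\lesssim1$.

A neutral oscillator vector $h\perp\Gamma_x$ can be written as
$h=\rho^{-1/2}Q^0_\beta h'$, with $h'$ of the same kind. Test (\ref{exp})
against $\chi_xgh'$. By (\ref{sizes}) and $|W|\lesssim\rho^{1/2}$, the terms
$B^l$ contribute ${\rm O}(\rho^{-1/2})$. So does the cutoff in $Y$, while that
in $Z$ is exponentially small. Thus, for the functions $g$ just listed,
\[
\{gh\}=\pm\rho^{-1/2}\{(Q^{\rm sl}_\beta g)h'\}+{\rm O}(\rho^{-1})\;.
\]
Using this once, respectively twice, we find
\begin{equation}
\{(\theta g_0)h\}={\rm O}(\rho^{-1/2})\;,\qquad
\{(W_lg_0)h\}={\rm O}(\rho^{-1})\;.
\label{exc}
\end{equation}
Now test (\ref{exp}) against $\chi_xg_0\Gamma_x$. The cutoff costs
$r^{-3}\asymp\rho^{-3/2}$. Since $B^1_\beta$ is odd in $Z$, it produces only
vectors orthogonal to $\Gamma_x$. By (\ref{sizes}) and (\ref{exc}),
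\begin{equation}
\{((D_\beta+\overline B_\beta^{\,*})g_0)\Gamma_x\}={\rm O}(\rho^{-3/2})\;,\qquad
\overline B_\beta=\la\Gamma_x,B^2_\beta\Gamma_x\ra\;.
\label{weak}
\end{equation}

We compute $\overline B_\beta$. The expectation of $Z_s\times Z_t$ vanishes, as
do all terms odd in the fermions of $\m$. This leaves the part of $M$ that is
linear in those fermions, contracted within a single plane $\m_{ij}$. Let
$T_{ij}$ be the diagonal matrix with entries $1$ at $i$ and $-1$ at $j$. On
$\m_{ij}$ we have $e_s=(\hat x_{ij})_sI$, with $I$ a quarter turn, and the
relevant part of $M$ is $T_A\Theta_\kappa(IT_A)\Theta_\kappa(T_{ij})$. Summed
over a basis of $\m_{ij}$, the expectation of
$\Theta_\alpha(T_A)\Theta_\kappa(T_A)$ is
$P^+_{\alpha\kappa}+P^-_{\alpha\kappa}=\delta_{\alpha\kappa}$, where $P^\pm$ are
the spectral projections of $(\hat x_{ij})_s\gamma^s$. Therefore
\begin{equation}
\overline B_\beta=-\i\gamma^s_{\alpha\beta}\sum_{i<j\ {\rm outer}}
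\frac{(\hat x_{ij})_s}{\rho_{ij}}\,\Theta_\alpha(T_{ij})
=[D_\beta,\log J^{1/2}]\;.
\label{canc}
\end{equation}

Finally we differentiate $u_\pi$ in $x$, transporting each $Z_{ij}$ by the
smallest rotation that follows $\hat x_{ij}$. The derivatives of $J^{1/2}$ and
of the argument $x+w$ give the left side of (\ref{weak}), by (\ref{canc}).
Three terms remain, and each is ${\rm O}(\rho^{-3/2})$:

i) The derivative of $\Gamma_x$ is $\rho^{-1}h$, with a neutral oscillator
vector $h$. We have $h\perp\Gamma_x$, because the Gaussian is real and
normalized, and a ${\rm Spin}(9)$ invariant one--form on $S^8$ vanishes. So
(\ref{exc}) applies.

ii) The derivative of $\chi_x$ is ${\rm O}(\rho^{-1})$ and is supported in
$|Y|\ge r/2$.

iii) The motion of $Z$ is normal to the slice, with velocity
${\rm O}(|Z|/\rho)$, which is ${\rm O}(\rho^{-3/2})$ on $\Gamma_x$. It
multiplies $\omega\psi_x$, and after integration by parts $\omega$ costs at most
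${\rm O}(1)$, as in (\ref{sizes}). \hfill$\square$

\subsection{The free equation}
\label{sec:free}

Write $D_\beta(\xi)=\gamma^s_{\alpha\beta}\Theta_\alpha(\xi_s)$ for the symbol.
Then $\{D_\alpha(\xi),D_\beta(\xi)\}=\delta_{\alpha\beta}\,\xi^2$, also for
complex $\xi$.

Consider two blocks and a null vector $0\ne\zeta\in\mathbb C^9$. The matrix
$\zeta_s\gamma^s$ has rank $8$, so the $D_\beta(\zeta)$ span a full set of
annihilation operators on $\mathbb C^{256}$. Their common kernel is a line,
fixed by the stabilizer of $\mathbb C\zeta$ in ${\rm Spin}(9,\mathbb C)$. It is
thus spanned by a highest weight vector of weight $(l,0,0,0)$, and among
$44,84,128$ only the $44$ has one. Hence
\begin{equation}
\bigcap_\beta\ker D_\beta(\zeta)=\mathbb C\,\zeta_s\zeta_t|st\ra\;.
\label{ker}
\end{equation}
In particular $\xi^2$ divides $D_\beta(\xi)\xi_s\xi_t|st\ra$. Since $\tau$ is a
multiple of $\partial_s\partial_t|z|^{-7}|st\ra$, it follows that
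$D_\beta\tau=0$ for $z\ne0$.

For any $k\ge2$, the free equation is controlled by the following lemma, proved
in the next subsection. We put $d_0(y)=\la y\ra$.

\medskip\noindent
{\bf Lemma 2} {\it Let $f:E_\pi\to\F_\z$ be smooth, with compact support off the
walls. Then there are functions $\varphi_\beta$, smooth off the walls, such that
there
\begin{equation}
\sum_\beta D_\beta\varphi_\beta=f\;,\qquad
|\varphi_\beta(y)|\le C_f\,\la y\ra^{-n-1}d_{k-2}(y)\,\rho(y)\;.
\label{test}
\end{equation}
The constant $C_f$ is bounded by a fixed Schwartz seminorm of $f$. If only one
wall $E_\sigma$ is removed, the same holds with the bound
$C_f\la y\ra^{-n}{\rm dist}(y,E_\sigma)$.}

\medskip
We use it as follows. If $\zeta$ is a Lipschitz cutoff with compact support off
the walls, equal to $1$ on the support of $f$, then integration by parts gives
\begin{equation}
|\la f,v\ra|\lesssim\int|\varphi|\,\bigl(\zeta\,|Dv|+|\nabla\zeta|\,|v|\bigr)\;.
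\label{parts}
\end{equation}
One consequence is a Liouville property:
\begin{equation}
D_\beta v=0\ \hbox{ off the walls}\;,\quad\int_{|y|<R}|v|={\rm o}(R^n)
\qquad\Longrightarrow\qquad v=0\;.
\label{liou}
\end{equation}
Indeed, $|\varphi|\lesssim\rho\la y\ra^{-n}$. A cutoff at $\rho\asymp\vartheta$
costs at most $\int_{\rho\lesssim\vartheta,\,|y|<R}|v|$, which tends to zero
with $\vartheta$. A cutoff at $|y|\asymp R$ costs $R^{-n}\int_{|y|<R}|v|$.

\subsection{Proof of Lemma 2}
\label{sec:lem}

If $S_{\alpha\beta}$ is symmetric and traceless, then
$D_\beta D_\alpha S_{\alpha\beta}=0$. So we may subtract
$D_\alpha S_{\alpha\beta}$ from $\varphi_\beta$ without changing
$D_\beta\varphi_\beta$. We first show which Taylor coefficients can be removed
in this way.

\smallskip
{\it Claim.} Let $0\ne\mathfrak n\subset\z$, and let $\varphi_\beta$ be
homogeneous polynomials of degree $l$ on $\mathfrak n^9$ with
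$D_\beta\varphi_\beta=0$. If $l=0$, or if $l=1$ and $\dim\mathfrak n\ge2$, then
$\varphi_\beta=D_\alpha S_{\alpha\beta}$ for a symmetric traceless $S$,
homogeneous of degree $l+1$.

\smallskip
Take adjoints in the scalar product on polynomials for which differentiation is
adjoint to multiplication. The claim then says that homogeneous polynomials
$\mu_\beta$ of degree $l$ with
\[
D_\alpha(\xi)\mu_\beta+D_\beta(\xi)\mu_\alpha=\delta_{\alpha\beta}\,h(\xi)
\]
have the form $\mu_\beta=D_\beta(\xi)\nu$. The equation implies
$D_\beta(\xi)h=\xi^2\mu_\beta$. It therefore suffices to show that $\xi^2$
divides $h$, given that $h$ has degree $l+1$ and that $D_\beta(\xi)h(\xi)=0$ for
all $\beta$ on the cone $\xi^2=0$.

$\bullet\ l=0$. Let $v\in\mathfrak n$ be a unit vector. For null $\zeta$,
(\ref{ker}) gives $h(\zeta\otimes v)=\zeta_s\zeta_t|st\ra\otimes h'(\zeta)$.
On a punctured null two--plane, $h'$ is holomorphic and homogeneous of degree
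$-1$, so it vanishes by Hartogs' theorem. As the vectors $\zeta\otimes v$ span,
$h=0$.

$\bullet\ l=1$. Let $v_1,v_2\in\mathfrak n$ be orthonormal and
$v_\pm=(v_1\pm\i v_2)/\sqrt2$. Represent $\Theta_\alpha(v_+)$ by Grassmann
variables $\theta_\alpha$, and $\Theta_\alpha(v_-)$ by
$\partial/\partial\theta_\alpha$. Take
\[
\xi=\lambda_+\zeta_+\otimes v_-+\lambda_-\zeta_-\otimes v_+\;,\qquad
\zeta_\pm^2=1\;,\quad\zeta_+\cdot\zeta_-=0\;.
\]
Such points are dense in the cone over the plane of $v_1,v_2$. With
$\gamma_\pm=\zeta_{\pm s}\gamma^s$, the equations read
$(\lambda_+\gamma_+\partial_\theta+\lambda_-\gamma_-\theta)h=0$. Their solution
is
\[
h=\exp\Bigl(-\frac{\lambda_-}{2\lambda_+}\,
\theta\cdot\gamma_+\gamma_-\theta\Bigr)h_0\;,
\]
where $h_0$ is the part of $h$ independent of $\theta$. The matrix
$\gamma_+\gamma_-$ is antisymmetric and invertible, so the part of degree $16$
in $\theta$ is a non--zero multiple of $(\lambda_-/\lambda_+)^8h_0$. Both parts
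are quadratic polynomials in $\lambda_\pm$, which forces $h_0=0$. Thus
$h=\xi^2\nu$ over each two--plane in $\mathfrak n$. Planes with a common line
give the same $\nu$, so all planes do. As $h$ is quadratic, $h=\xi^2\nu$
everywhere. This proves the claim.

\smallskip
Now start from $\varphi_\beta=\frac18D_\beta(-\Delta)^{-1}f$, and correct it
successively along the subspaces $E_\sigma\subset E_\pi$ with
$j=1,\ldots,k-1$ blocks. On $E_\pi$, $d_j$ is comparable to the distance from
their union. Suppose that $\varphi$ is smooth where $d_{j-1}>0$, and that
\begin{equation}
|\partial^m\varphi|\lesssim\la y\ra^{-n-1}d_{j-1}^{\,2-|m|}
\label{ind}
\end{equation}
for all multi--indices $m$. This is true for $j=1$.

For $\sigma$ with $j$ blocks write $y=y'+y''$, with $y'\in E_\sigma$ and $y''$
in the normal space $\mathfrak n^9$, where $\dim\mathfrak n=k-j$. The
neighbourhoods $|y''|<c\,d_{j-1}(y')$ of the different $E_\sigma$ are disjoint
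for small $c$. By the claim with $l=0$, there is an $S$, linear in $y''$ and in
$\varphi(y')$, such that $\varphi_\beta-D_\alpha S_{\alpha\beta}$ vanishes on
$E_\sigma$. Its tangential derivatives and $f$ vanish there too. So its part
linear in $y''$ satisfies the hypothesis of the claim with $l=1$, and for
$j\le k-2$ we remove that part by adding a quadratic term to $S$.

We cut $S$ off to the above neighbourhood, smoothly on the scale $d_{j-1}$. The
corrected $\varphi$ still satisfies (\ref{ind}). For $j\le k-2$ it vanishes to
second order on each $E_\sigma$, so Taylor's formula gives (\ref{ind}) with
$d_j$ in place of $d_{j-1}$. For $j=k-1$ it vanishes on the walls, which gives
(\ref{test}). All steps are linear and use finitely many derivatives of $f$.
For a single wall, perform only the last step, with $\la y\ra$ in place of
$d_{k-2}$. \hfill$\square$

\subsection{The decay estimate}

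We prove (a) by induction on $N$. The statement for smaller sizes, together
with (\ref{cell}) for $k=1$, gives $|Y|^2\Omega_\pi\in{\rm L}^2$ for all
partitions with $k\ge2$. So Lemma 1 applies.

Fix $p$ and $K$ in $\Lambda$. Since $[\Omega_N]\le1$, we have
$\Lambda[\Omega_N]\lesssim\la X\ra^\lambda$ for some $\lambda>0$. We show that
$\lambda$ can be replaced by $\lambda'=3\lambda/4$ if $\lambda\ge p$, and by
$\lambda'=0$ if $\lambda<p$. Finitely many such steps prove (a). For $L\ge1$ put
\[
\nu_L(X)=(1+|X|)^{\lambda'}(1+|X|/L)^{\lambda-\lambda'}\;,\qquad
M_L=\sup_X\frac{\Lambda[\Omega_N]}{\nu_L}<\infty\;.
\]
We must show that $M_L$ stays bounded as $L\to\infty$. Suppose not. Choose $X_L$
where the quotient is at least $M_L/2$, and let $a_L=[\Omega_N](X_L)$. Then
$|X_L|\to\infty$ and
\begin{equation}
[\Omega_N](X)\le2a_L\,\frac{\Lambda(X_L)}{\Lambda(X)}\,
\frac{\nu_L(X)}{\nu_L(X_L)}\;.
\label{max}
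\end{equation}
We pass to subsequences without comment.

\smallskip
i) {\it $q=1+d_N(X_L)$ is bounded.} Diagonalize a commuting tuple nearest to
$X_L$, and put two eigenvalues in the same block if their distance is
${\rm O}(q)$. This gives a partition $\pi$ and points $x=x_L\in E_\pi$ with
$X_L\in G\cdot B(x,Cq)$ and $q/\rho\to0$. (If $k=1$, the slice is $\g^9$ and
the terms with $Z$ or $\rho$ are absent.)

Suppose $q\to\infty$. Multiply $\psi_x$ by an invariant cutoff between
$G\cdot B(X_L,1)$ and $G\cdot B(X_L,2)$, and by $\chi(|W+Z|/C'q)$ with $C'$
large. By (\ref{slice}) and (\ref{max}), the product $\psi$ has
$\|\psi\|\asymp a_L$ and $\|\widetilde Q\psi\|\lesssim a_L$. So (\ref{en}) gives
$\E(\psi)^2\lesssim q\,a_L^2$. The form of $H$ for the blocks and of $H^0$ then
implies
\[
\int\bigl(V(Y)+q^2|Z|^2\bigr)|\psi|^2\lesssim q^2a_L^2\;.
\]
But on the support of $\psi$ we have $|Y|\lesssim q$, while $Y+Z$ is at distance
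at least $q/2$ from the commuting tuples in $\mathfrak l^9$. By homogeneity and
compactness, $V(Y)+q^2|Z|^2\gtrsim q^4$ there, a contradiction.

Hence $X_L\in G\cdot B(x_L,C)$, with $k\ge2$ and $\rho_L=\rho(x_L)\to\infty$.

\smallskip
ii) {\it $|u_\pi(x_L)|\gtrsim a_L$.} The function $\psi_{x_L}/a_L$ has norm
$\gtrsim1$ on a fixed ball. By (\ref{cell}) and (\ref{max}) it has norm
$\lesssim1$ on each cell. Cut it off at any fixed radius and apply (\ref{en}).
Then $\E$ stays bounded, so the component orthogonal to $\Gamma_{x_L}$ and the
terms $B^l$ tend to zero. The component along $\Gamma_{x_L}$ is bounded in
${\rm H}^1$. It therefore converges in ${\rm L}^2_{\rm loc}$ to a function
$g(w,Y)\ne0$, invariant under each ${\rm SU}(N_a)$, with
\[
Q^{\rm sl}_\beta g=0\;,\qquad
\sup_{w_0}\int_{|w-w_0|\le1}\int|g|^2\,\d Y\,\d w<\infty\;.
\]
Applying $\|Q^{\rm sl}\cdot\|^2=\|\nabla_w\cdot\|^2+\|Q^{\rm cl}\cdot\|^2$ to
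cutoffs of $g$ and of its $w$--derivatives, we get
$\int_{|w|<R}\int|\nabla_w^mg|^2\lesssim R^{n-2m}$ for all $m$. So $g$ is a
polynomial in $w$, and by the uniform bound it is constant. By (I),
$g=v\otimes\Omega_\pi$ with $v\ne0$. Finally $u_\pi(x_L)/a_L\to v$, because the
cell bound controls the region of large $Y$.

\smallskip
iii) {\it The scale $\rho_L$.} Collect the blocks into $k'<k$ groups, two blocks
being in the same group if their distance is ${\rm O}(\rho_L)$. Let $x_L^*$ be
obtained from $x_L$ by collapsing each group to its centre of mass, and put
\[
v_L(y)=u_\pi(x_L^*+\rho_Ly)/a_L\;.
\]
Consider compact sets that avoid the walls within groups. By Lemma 1,
(\ref{cell}) and (\ref{max}), $v_L$ is bounded there and
$D_\beta v_L={\rm O}(\rho_L^{-1/2})$. Since $D_\beta$ is elliptic, $v_L$
converges locally uniformly to a solution $v$ of the free equation, and
$v\ne0$ by ii).

In (\ref{max}), the ratios of the $d_j$ with $j<k'$ tend to $1$. So does the
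ratio of the $\nu_L$ if $k'>1$. Hence
\[
|v(y)|\lesssim\la y\ra^{\lambda''}\sum_{\rm forests}\ \prod_{{\rm edges}\ ab}
|y_a-y_b|^{-p}\;,
\]
where the forests consist of one spanning tree for each group, and
$\lambda''=\lambda$ if $k'=1$, $\lambda''=0$ otherwise. The edge vectors of a
forest are independent coordinates in $\mathbb R^9$, and $p<9$. Thus
\[
\int_{|y|<R}|v|\lesssim R^{\,n-p(k-k')+\lambda''}\;.
\]
By (\ref{liou}) this is possible only if $k'=1$ and $\lambda\ge p(k-1)$.

In that case $\lambda'=3\lambda/4$ and $|X_L|\asymp\rho_L$. Moreover,
$|u_\pi|\gtrsim a_L$ on a ball of radius $c\rho_L$ about $x_L$. By (\ref{hw})
below, this ball contains $\gtrsim\rho_L^{n/2}$ points $x$ whose sets
$G\cdot\mathcal C(x,0)$ are disjoint. Since $\|\Omega_N\|=1$, Lemma 1 gives
$a_L\lesssim\rho_L^{-n/4}$, and so
\[
M_L\lesssim\rho_L^{(p-9/4)(k-1)-3\lambda/4}\le\rho_L^{(p-9)(k-1)/4}\le1\;.
\]
This contradiction proves (a).

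\subsection{Merging two blocks}

Put $A(x)=\prod_{j<k}d_j(x)^{-9+\varepsilon}$ for $x\in E_\pi$. By (a) and
(\ref{cell}), the norm of $\psi_x$ on the part $|Y|\ge q$ of a cell is
$\lesssim(1+q)^{-4}A(x)$. By Lemma 1,
\begin{equation}
|u_\pi|\lesssim A\;,\qquad|D_\beta u_\pi|\lesssim\rho^{-3/2}A\;.
\label{ub}
\end{equation}

For $k=2$ and $z=x_1-x_2$, the function $u_\pi$ is ${\rm Spin}(9)$ equivariant.
The only ${\rm Spin}(8)$ singlet in $\mathbb C^{256}$ lies in the $44$
\cite[Section 4.2]{f}, so $u_\pi=c(|z|)\tau(z)$. Since $D_\beta\tau=0$,
(\ref{ub}) gives $|c'|\lesssim|z|^{-3/2+\varepsilon}$. Hence
\begin{equation}
u_\pi=c_{N_1N_2}\tau(z)+{\rm O}(|z|^{-9-1/3})\;.
\label{two}
\end{equation}

\noindent
{\bf Lemma 3} {\it Let $\sigma$ have at least two blocks, and let $x\in E_\sigma$
with $\rho=\rho(x)$ large and $|x|\le\rho^{5/4}$. Put $\ell=\rho^{1/4}$. In the
root mean square over $w\in E_\sigma$, $|w|\le\ell$,
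\begin{equation}
\|\psi_\sigma(x+w,\cdot)-u_\sigma(x+w)\otimes\Omega_\sigma\otimes\Gamma_{x+w}\|
_{{\rm L}^2(|Y|\le\ell,\,|Z|\le1)}\lesssim\rho^{-1/8}A(x)\;.
\label{strong}
\end{equation}
Let $\pi$ arise by splitting a block of $\sigma$ into blocks $a,b$, and let $z$
denote their relative displacement, at fixed centre of mass. If $|z|$ is large
and $|z|\le\rho^{1/80}$, then in the same sense}
\begin{equation}
|u_\pi(x+w+z)-u_\sigma(x+w)\otimes c_{N_aN_b}\tau(z)|\lesssim|z|^{-9-1/3}A(x)\;.
\label{match}
\end{equation}

\noindent
{\it Proof.} We first work on the slice $\Sigma_x$ for $\sigma$, dividing squared
norms by the volume of the ball $|w|\le\ell$. Let
$\psi=\chi(|W+Z|/8\ell)\psi_x$ and
$v(w)=\la\Omega_\sigma\otimes\Gamma_x,\psi(w,\cdot)\ra$. By (\ref{en}),
$\E(\psi)\lesssim\rho^{-1/4}A$. This bounds $\nabla v$, and also the part of
$\psi$ orthogonal to $\Gamma_x$. In each block we apply (\ref{poinc}) to
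$\la\Gamma_x,\psi\ra$, cut off at $|Y_a|=q=\rho^{1/20}$. The part orthogonal to
$\Omega_{N_a}$ is then $\lesssim(q\rho^{-1/4}+q^{-4})A$. Altogether,
\begin{equation}
\|\psi-v\otimes\Omega_\sigma\otimes\Gamma_x\|+\|\nabla v\|\lesssim\rho^{-1/5}A\;.
\label{frozen}
\end{equation}

The quantities in the lemma refer to normal spaces based at points
${\rm O}(\ell)$ away from $x$. We move this base point back to $x$ along a
segment, transporting the components $Z_{ij}$ that are outer for $\sigma$ as in
Lemma 1. On $|Z|\le1$, each argument of $\Omega_N$ moves by
${\rm O}(\ell/\rho)$. The intermediate surfaces obey the upper bound in
(\ref{slice}) (Appendix 1). Moreover, $H\Omega_N=0$ and $V\ge0$ bound the norm
of $\nabla\Omega_N$ on an invariant set near $G\cdot x$ by $C|x|^{1/2}$ times
the norm of $\Omega_N$ on its unit neighbourhood. So the restricted wave
function changes in ${\rm L}^2$ by
\[
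{\rm O}(\ell\rho^{-1}|x|^{1/2}A)={\rm O}(\rho^{-1/8}A)\;.
\]
The outer factors of $J$ and $\Gamma$ change by a relative amount
${\rm O}(\ell/\rho)$, and the region $|Y|>\ell$ contributes
${\rm O}(\ell^{-4}A)$ to $u_\sigma$. With (\ref{frozen}) this gives
$u_\sigma(x+w)=v(w)+{\rm O}(\rho^{-1/8}A)$ in the mean, and then (\ref{strong}).

Equations (\ref{two}) and (\ref{strong}) prove (b) and (c) for $k=2$, for all
$N$. In particular, the constant in (\ref{two}) does not depend on $\eta$.

After the same transport, $u_\pi(x+w+z)$ becomes an integral over the part of
$\Sigma_x$ on which the merged block lies in its own slice $\Sigma_z$. There
$J$ and $\Gamma$ factorize into those for $x$ and for $z$. We may replace $r$ by
$|z|^{1/2}$, and drop the outer components from $\chi(|Z|)$, at a cost
${\rm O}(\rho^{-1/2}A)$. Now insert (\ref{frozen}), using (\ref{slice}) for the
merged block to restrict the error to $\Sigma_z$. We obtain
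\[
u_\pi(x+w+z)=\bigl(1+{\rm O}(|z|^{-2})\bigr)\,v(w)\otimes u(z)
+{\rm O}(\rho^{-1/8}A)\;.
\]
Here $u$ is the two--block function of $\Omega_{N_a+N_b}$, defined with the
marginal of $\eta$. The prefactor comes from the cutoffs on the other blocks.
Since $\rho^{-1/8}\le|z|^{-10}$, (\ref{match}) follows from (\ref{two}).
\hfill$\square$

\subsection{Determination of $U_\pi$}

Let $u^R_\pi(y)=R^nu_\pi(Ry)$. We claim that, for some $\delta>0$ and all
$R\le R'\le2R$,
\begin{equation}
|u_\pi^{R'}-u_\pi^R|\lesssim R^{-\delta}\qquad\hbox{on}\quad
\mathcal K_R=\{\rho(y)\ge R^{-\delta},\ |y|\le R^\delta\}\;.
\label{cauchy}
\end{equation}
For $k=2$ this follows from (\ref{two}). Let $k\ge3$, and assume (\ref{cauchy})
for $k-1$ blocks with exponent $\delta_1$. Put $T=R^{1/100}$ and
$\vartheta=R^{-\delta_2}$, with $\delta_2$ small. We apply (\ref{parts}) to
$v=u_\pi^{R'}-u_\pi^R$, with $\zeta$ cutting off at $|y|\asymp1/\vartheta$, at
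$d_{k-2}\asymp\vartheta$, and at $\rho\asymp T/R$.

On the support of $\zeta$, the integral of $\prod_{j<k}d_j^{-9}$ is at most a
power of $\log R$. So (\ref{ub}) and (\ref{test}) give the following
contributions, each to be multiplied by $C_f$.

i) Since $|\varphi|\lesssim\rho$, the term with $Dv$ is
${\rm O}(R^\varepsilon T^{-1/2})$.

ii) For the first two cutoffs, $|\nabla\zeta||\varphi|\lesssim\vartheta$. They
contribute ${\rm O}(R^\varepsilon\vartheta)$.

iii) On the layer $\rho\asymp T/R$ around a wall $E_\sigma$ we have
$|\nabla\zeta||\varphi|\lesssim1$. Lemma 3 applies there, and integrating
(\ref{match}) gives
\begin{equation}
\int_{\rm layer}|u_\pi^R-u_\sigma^R\otimes c_{N_aN_b}\tau|
\lesssim R^\varepsilon T^{-1/3}\;,
\label{layer}
\end{equation}
and likewise for $R'$. The integral of $|\tau|$ across the layer is
${\rm O}(1)$. By the induction hypothesis, the layer thus contributes
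${\rm O}(R^\varepsilon T^{-1/3}+\vartheta^{-n}R^{-\delta_1})$.

\smallskip
Hence $|\la f,v\ra|\lesssim C_fR^{-\delta_3}$ with some $\delta_3>0$. Take for
$f$ a radial bump of integral $1$ and radius $cR^{-\delta}$ about
$y\in\mathcal K_R$, times a unit vector. Then $C_f\lesssim R^{C\delta}$. The
bump differs from the point mass at $y$ by the Laplacian of a function supported
in the same ball, whose gradient is bounded in ${\rm L}^1$. Since
$-\Delta=2D_\beta^2$, the average of $v$ differs from $v(y)$ by at most
$C\sup|Dv|\lesssim R^{-1/2+C\delta}$. For small $\delta$ this proves
(\ref{cauchy}).

Summing (\ref{cauchy}) over dyadic scales, we find a limit $U_\pi$ with
$|u^R_\pi-U_\pi|\lesssim R^{-\delta}$ on $\mathcal K_R$. It is homogeneous of
degree $-n$, and solves the free equation by (\ref{ub}). Together with
(\ref{strong}) this proves (b). For $|y|=1$, the choice
$R\asymp\rho(y)^{-1/\delta}$ in (\ref{ub}) gives (\ref{Ub}).

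Next let $v$ be the difference (\ref{fact}), on a small ball about a point of
$E_\sigma$ that meets no other wall. It solves the free equation off $E_\sigma$.
Let $y$ be near the centre of the ball, at distance $q$ from the wall, and let
$f$ be a radial bump of radius $q/2$ about $y$. The single--wall case of Lemma
2, rescaled by $q$, gives
\[
|\varphi(\tilde y)|\lesssim(q+|\tilde y-y|)^{-n}\,{\rm dist}(\tilde y,E_\sigma)\;.
\]
Apply (\ref{parts}) to $v^R=u^R_\pi-U_\sigma\otimes c_{N_aN_b}\tau$, cutting off
at the boundary of the ball and at $\rho\asymp T/R$. As $R\to\infty$, the term
with $Dv^R$ and the layer term vanish, by i) and (\ref{layer}). The remaining
term is at most $C\int\rho\,|v^R|$, taken over the part $\rho\gtrsim T/R$ of the
ball, with $C$ independent of $q$. This integral is bounded on $\mathcal K_R$ by
(\ref{Ub}), and is ${\rm O}(R^{\varepsilon-\delta})$ off $\mathcal K_R$. So
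$v(y)$ is bounded uniformly in $q$. A bounded harmonic function extends smoothly
across a subspace of codimension $9$, which proves (\ref{fact}).

Finally, let $v$ be the difference of two solutions obeying (\ref{fact}) and
(\ref{Ub}). It is smooth where $d_{k-2}>0$, so in (\ref{parts}) the cutoff at
the walls can be removed. By (\ref{test}) and (\ref{Ub}), the cutoffs at
$d_{k-2}\asymp\vartheta$ and $|y|\asymp1/\vartheta$ cost
${\rm O}(\vartheta^{1/2})$. Thus $v=0$, and the theorem is proved.

\section*{Appendix 1}

We first prove (\ref{slice}). A point $X$ of an orbit that is nearest to $x$
satisfies $x_s\times X_s=0$. Hence
$G\cdot B(x,q)=G\cdot(\Sigma_x\cap B(x,q))$. Let $G_\pi$ be the block diagonal
subgroup. The map
\[
G\times_{G_\pi}\bigl(\Sigma_x\cap B(x,c_0\rho)\bigr)\to\g^9
\]
has Jacobian proportional to $\det(\hat\rho(1+\Xi))\asymp J(x)$. Its fibres are
therefore discrete. They form a semialgebraic family, with $x$ among the
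parameters, so their cardinality is uniformly bounded \cite{bcr}. The area
formula now gives (\ref{slice}).

Suppose the slice is replaced by a $G_\pi$--invariant graph over it, through $x$
and of slope at most $c_0$, taken from a fixed semialgebraic family. For
$A\in\m$, the components of $A\times X$ tangent to $\Sigma_x$ are
${\rm O}(c_0\rho|A|)$. So $\Xi$ changes by ${\rm O}(c_0)$, and the inequality
$\lesssim$ in (\ref{slice}) persists. The surfaces in the proof of Lemma 3 are
of this kind.

For diagonal tuples $x,x'$ and unitary $U$,
\begin{equation}
|Ux'U^*-x|^2=\sum_{i,j}|U_{ij}|^2|x_i-x'_j|^2
\ge\min_{\varsigma\in S_N}\sum_i|x_i-x'_{\varsigma(i)}|^2\;,
\label{hw}
\end{equation}
by Birkhoff's theorem on doubly stochastic matrices, as in \cite{hw}. If $x$ is
within $d$ of a commuting tuple with $j$ distinct eigenvalues, it thus has a
spanning tree with at most $j-1$ edges longer than $2d$. Conversely, we may
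delete the $j-1$ longest edges of a minimal spanning tree and collapse the
components. So $d_j(x)$ is comparable to the length of the $j$-th longest edge.

To prove (\ref{cell}), note that $d_j(X)\asymp d_j(x)$ on the cell for $j<k$.
Split the cell into pieces on which $1+d_j(X)\asymp R_j$ for $j\ge k$, with
dyadic $R_j$. For $X$ in such a piece, let $X'=Ux'U^*$ be a nearest commuting
tuple. Then $|X'-x|^2\lesssim\rho$. By (\ref{hw}) we can order $x'$ so that
$|x'_i-x_i|\lesssim\rho^{1/2}$, and then
$|U_{ij}|^2\lesssim\rho/\rho_{ij}^2$ for $i,j$ in different blocks.
Consequently, each diagonal block of $U$ is within ${\rm O}(1/\rho)$ of a
unitary, and
\[
X'_{aa}-x_a=U_{aa}(x'_{aa}-x_a)U_{aa}^*+{\rm O}(1)\;.
\]
So the block means of $x'$ are within ${\rm O}(R_N)$ of those of $x+w_0$.

A minimal spanning tree of $x'$ consists of $k-1$ long edges and of spanning
trees of the blocks, whose edges have lengths $\lesssim R_k,\ldots,R_{N-1}$. In
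particular $|Y|\lesssim R_k$. The block means and the short edges determine
$x'$, and the orbit of $X$ passes within ${\rm O}(R_N)$ of $x'$. The piece is
therefore covered by
\[
{\rm O}\Bigl(R_N^{18N^2}\prod_{j=k}^{N-1}R_j^9\Bigr)
\]
sets $G\cdot B(X,1)$ centred in it. Multiplying by $\Lambda^{-2}$ and summing
over the dyadic $R_j$ with $R_k\gtrsim q$ gives (\ref{cell}). For $k=1$ the mean
of $x'$ is zero, and the same count applies to all of $\g^9$. This also gives
Remark 2.

\section*{Appendix 2}

We prove (\ref{en}). From the form of $H^0_{ij}\ge0$, and of $H$ for the blocks,
\[
\|\nabla_{Z_{ij}}\psi\|+\rho_{ij}\|Z_{ij}\psi\|\lesssim\E+\rho_{ij}^{1/2}\|\psi\|\;,
\qquad\|\nabla_W\psi\|\lesssim\E+q^{1/2}\|\psi\|\;.
\]
The terms $W\times Z$ and $Z\times Z$ are at most $Cq\|Z\psi\|$, which obeys the
required bound. So does $\omega^1$, in which $\hat\rho^{-1}$ and $\nabla_Z$
refer to the same pair of blocks. The term with $M$ is
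${\rm O}(\rho^{-1})\|\psi\|$, and
\[
\|\omega^3\psi\|\lesssim\frac q\rho\bigl(\E+q^{1/2}\|\psi\|\bigr)\;.
\]
It remains to treat $\rho_{ab}^{-1}Z_{ac}\nabla_{Z_{cb}}$, with $a,b,c$
distinct. The oscillators between $c$ and $b$ commute with $Z_{ac}$, and
$|Z_{ac}|\le q$. Hence
\[
\|\nabla_{Z_{cb}}Z_{ac}\psi\|\lesssim q\E+\rho_{cb}^{1/2}\|Z_{ac}\psi\|
\lesssim q\E+\rho_{cb}^{1/2}\rho_{ac}^{-1/2}\bigl(\E+\|\psi\|\bigr)\;,
\]
and (\ref{tri}) applies. Since $\|\Xi\|\le\frac12$, the bounds on
$\omega^1,\omega^2,\omega^3$ carry over to $\omega$. This proves the first
inequality in (\ref{en}). The second follows by absorbing $(q/\rho)\E$, for
$c_0$ small.

\end{document}
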